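# Non-uniform cocycles over uniquely ergodic systems and a sharp threshold on linearly repetitive subshifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** A continuous matrix cocycle is uniform when its growth rate converges uniformly to the Lyapunov exponent. Scalar cocycles over a uniquely ergodic homeomorphism are always uniform. Walters asked in 1986 whether some $2\times2$ cocycle fails to be uniform whenever the invariant measure has no atom. We prove that this is the case. The example is a Schrödinger cocycle at the ground energy. On linearly repetitive subshifts, where locally constant cocycles are known to be uniform, we moreover find the exact regularity at which uniformity is lost: all cocycles with variations $O(\varepsilon_n)$ are uniform if and only if $\sum n^{-2}\log(1/\varepsilon_n)$ diverges.

## 1. Introduction

We study products of matrices along the orbits of a homeomorphism $T$ of a compact metrizable space $X$. Throughout the paper $T$ is *uniquely ergodic*, with invariant probability $\mu$. A *cocycle* is a continuous map $A:X\to GL(p,\mathbb R)$. Its iterates are

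$$A_n(x)=A(T^{n-1}x)\cdots A(x),\qquad A_{-n}(x)=A_n(T^{-n}x)^{-1},$$

and its *Lyapunov exponent* is

$$L(A)=\inf_{n\ge1}\frac1n\int\log\|A_n\|\,d\mu .$$

The functions $\frac1n\log\|A_n\|$ converge to $L(A)$ almost everywhere. The cocycle is *uniform* if they converge uniformly on $X$. Our examples are the *Schrödinger cocycles*

$$S_f(x)=\begin{pmatrix}f(x)&-1\\1&0\end{pmatrix},\qquad f\in C(X,\mathbb R).$$

For $p=1$, unique ergodicity makes every cocycle uniform. For $p\ge 2$, Furman [14] showed that the upper bound is still uniform, but examples of Herman [16] and Walters [26] show that the lower bound need not be. Walters asked whether this failure is universal (see also [20]):

*Does every uniquely ergodic homeomorphism with a non-atomic invariant measure admit a non-uniform cocycle with values in $GL(2,\mathbb R)$?*

The known positive answers use some structure of the base. They cover irrational rotations [16, 20] and odometers [1]. Lin and Tian [21] treat further classes, among them the minimal systems that are not topologically weakly mixing.

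Other results point in the opposite direction. By Bochi's theorem [5], a generic $SL(2,\mathbb R)$ cocycle is uniformly hyperbolic or has zero exponent, and is thus uniform. Every locally constant $SL(2,\mathbb R)$ cocycle is uniform on a linearly repetitive subshift, by Lenz [19], and on a Boshernitzan subshift, by Damanik and Lenz [9]. These two results underlie the general theorems on zero measure spectrum for one-dimensional quasicrystals [7]. As far as we know, Walters' question has remained open in general. We answer it.

**Theorem 1.** *Let $T$ be a uniquely ergodic homeomorphism of an infinite compact metrizable space $X$. There is $f\in C(X,\mathbb R)$ such that $S_f$ is not uniform.*

If $X$ is finite, it is a single periodic orbit and every cocycle is uniform. So the hypothesis cannot be weakened.

Theorem 1 applies in particular to the Fibonacci subshift, on which all locally constant cocycles are uniform. Uniformity must therefore be lost at some modulus of continuity. Theorem 5 locates this transition exactly, on every infinite linearly repetitive subshift.

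The counting argument behind our uniformity results comes from the work of Garibaldi, Petite and Thieullen [15, section 5] on Frenkel–Kontorova chains. They take a finite configuration that is optimal at the ground action level and copy it onto the occurrences of its pattern. Linear repetitivity makes the copies fill a fixed proportion of the line. The growth rate of the Mañé potential is then bounded by a fixed fraction of itself, so it vanishes. A related count appears in the subadditive ergodic theorems of [8].

We let the proportion depend on the scale, since a continuous cocycle allows only approximate copies. When the proportions are not summable, the same contraction excludes non-uniformity. When they are summable, we compare all close returns with the optimal configuration at the ground energy, a step that resembles the copying in [15], and we show that these returns consume only part of the exponent. Unique ergodicity always allows a choice of metric that puts us in the second case.

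The bottom of the spectrum was used as a source of non-uniform hyperbolicity by Bjerklöv [4], for Diophantine rotations. Inductions on returns to a critical point go back to Benedicks and Carleson [3] and, for cocycles, to Young [28]. Our induction uses only positivity of quadratic forms. It needs neither differentiability nor exclusion of parameters.

## 2. Main results

To $f\in C(X,\mathbb R)$ and $x\in X$ we associate the operator on $\ell^2(\mathbb Z)$

$$(H^f_x\psi)(j)=-\psi(j+1)-\psi(j-1)+f(T^jx)\psi(j).$$

The transfer matrices of the equation $H_x^f\psi=E\psi$ are the iterates of $S_{f-E}$. Our construction requires a metric and a point that returns slowly to itself.

**Hypotheses 2.** There are a metric $d\le1$ defining the topology of $X$, a point $z\in X$, and constants $\Lambda\ge1$, $\delta\in(0,1]$ such that, for both signs,

- (H1) $d(T^{\pm1}x,T^{\pm1}y)\le\Lambda\, d(x,y)$ for all $x,y\in X$;
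- (H2) $\prod_{j=1}^n d(T^{\pm j}z,z)\ge\delta^n$ for all $n\ge1$.

**Theorem 3.** *Assume (H1) and (H2). Let*

$$\Gamma=12\Lambda/\delta,\qquad \lambda\ge2\Gamma^4/\delta,\qquad f=\lambda\, d(\cdot,z),\qquad E=\min\operatorname{spec}H^f_z .$$

*Then $L(S_{f-E})\ge\log(\lambda\delta/2)>0$, and $S_{f-E}$ is not uniform.*

Now let $X$ be a two-sided subshift on a finite alphabet and $T$ the shift. For $n\ge1$ we write

$$[x]_n=\{y\in X: y_i=x_i\text{ for }|i|<n\},\qquad \operatorname{var}_n(A)=\sup_{x\in X,\ y\in[x]_n}\|A(x)-A(y)\| .$$

**Definition 4.** The subshift $X$ is *linearly repetitive* if there is $C$ such that, for all $n$, every word of $X$ of length at least $Cn$ contains all the words of $X$ of length $n$.

Primitive substitution subshifts are examples [12].

**Theorem 5.** *Let $X$ be an infinite linearly repetitive subshift and $(\varepsilon_n)_{n\ge1}$ a non-increasing sequence in $(0,1]$.*

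1. *If $\sum n^{-2}\log(1/\varepsilon_n)=\infty$, every cocycle $A:X\to GL(p,\mathbb R)$ with $\operatorname{var}_n(A)=O(\varepsilon_n)$ is uniform, and its Oseledets splitting extends continuously to $X$.*
2. *If $\sum n^{-2}\log(1/\varepsilon_n)<\infty$, there is a continuous $f$ with $\operatorname{var}_n(f)=O(\varepsilon_n)$ such that $S_f$ is not uniform.*

For instance, variations of order $\exp(-n/(\log n)^s)$ force uniformity exactly when $s\le1$. The same series decides a basic identity in the spectral theory of quasicrystals. This identity was known for locally constant $f$ [19] and for generic continuous $f$ [10].

**Corollary 6.** *In the setting of theorem 5, the identity*

$$\operatorname{spec}H_x^f=\{E\in\mathbb R: L(S_{f-E})=0\}\qquad(x\in X)$$

*holds for all continuous $f$ with $\operatorname{var}_n(f)=O(\varepsilon_n)$ if and only if $\sum n^{-2}\log(1/\varepsilon_n)=\infty$.*

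A minimal uniquely ergodic subshift satisfies *Boshernitzan's condition* if, for some $c>0$ and infinitely many $N$, each of its words of length $N$ defines a cylinder of measure at least $c/N$. All Sturmian subshifts do [7]. The next result extends the theorem of [9] to Hölder cocycles and to all dimensions.

**Theorem 7.** *On a subshift satisfying Boshernitzan's condition, every cocycle $A:X\to GL(p,\mathbb R)$ with exponentially decaying variations is uniform, and its Oseledets splitting extends continuously to $X$.*

A cocycle has an *exponential dichotomy* if there are a continuous invariant splitting $\mathbb R^p=s(x)\oplus u(x)$ and constants $C,\kappa>0$ with

$$\|A_n(x)|_{s(x)}\|\le Ce^{-\kappa n},\qquad \|A_{-n}(x)|_{u(x)}\|\le Ce^{-\kappa n}\qquad(x\in X,\ n\ge0).$$

An $SL(2,\mathbb R)$ cocycle with this property is called *uniformly hyperbolic*. Such a cocycle is uniform, as one sees by applying unique ergodicity to $\log\|A|_u\|$. This is the only open obstruction.

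**Theorem 8.** *If $\mu$ has no atom, every $SL(2,\mathbb R)$ cocycle that is not uniformly hyperbolic is a $C^0$ limit of non-uniform $SL(2,\mathbb R)$ cocycles.*

Besides the Oseledets theorem, we use the following known facts.

- (F1) An $SL(2,\mathbb R)$ cocycle is uniformly hyperbolic if and only if $\|A_n(x)\|\ge ce^{\kappa n}$ for some $c,\kappa>0$ and all $x\in X$, $n\ge0$ [27]. In particular, a uniform one with positive exponent is uniformly hyperbolic.
- (F2) If $S_{f-E}$ is uniformly hyperbolic, then $E\notin\operatorname{spec}H^f_x$ for every $x$. If $T$ is minimal, the spectrum does not depend on $x$ and the converse holds [17].
- (F3) If $T$ is minimal and $\sup_{n\in\mathbb Z}\|A_n(x)v\|=\infty$ for all $x$ and all $v\neq0$, then $A$ has an exponential dichotomy [23, 24].
- (F4) An infinite linearly repetitive subshift is minimal and uniquely ergodic. There is an integer $K$ such that consecutive visits of any orbit to any cylinder $[x]_n$ are separated by at least $n/K$ and at most $Kn$ steps [12, 13]. Consequently $1/(Kn)\le\mu([x]_n)\le K/n$.

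Section 3 proves theorem 3. Section 4 constructs a metric satisfying hypotheses 2, which gives theorem 1. Section 5 proves theorem 5 and corollary 6, and section 6 proves theorem 7. Theorem 8 is proved in the appendix by an independent perturbation argument, which gives no control of the modulus of continuity.

## 3. Ground energy and non-uniform cocycles

In this section we keep the assumptions and notation of theorem 3. Put $\varphi=d(\cdot,z)$ and $H_x=H_x^{\lambda\varphi}$. For a finite set $I\subset\mathbb Z$, let $H_{x,I}$ be the compression of $H_x$ to $\ell^2(I)$. Since $\varphi\ge0$ and $\varphi(z)=0$, we have $-2\le E\le0$. Note also that $\lambda\ge12$.

The main estimate says that an orbit segment can approach the ground energy only by approaching $z$.

**Proposition 9.** *For every $r>0$, the following property holds for all $x\in X$ and all finite $I\subset\mathbb Z$:*

$$\varphi(T^jx)\ge r\ \text{ for all }j\in I\quad\Longrightarrow\quad H_{x,I}-E\ge\frac{\lambda r}2 .\tag{$P_r$}$$

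We first record how this property bounds determinants.

**Lemma 10.** *Let $r>0$ and assume $(P_s)$ for all $s\ge r$. If $\varphi(T^jx)\ge r$ for all $j\in I$, then*

$$\det(H_{x,I}-E)\ge\prod_{j\in I}\frac{\lambda\varphi(T^jx)}2 .$$

*Proof.* Order the values $\varphi(T^jx)$, $j\in I$, as $s_1\le\dots\le s_n$. Remove the sites carrying $s_1,\dots,s_{k-1}$ and apply $(P_{s_k})$ to the remaining ones. This shows that $H_{x,I}-E\ge\lambda s_k/2$, as a quadratic form, on a subspace of codimension $k-1$. By the min-max principle, the $k$-th lowest eigenvalue is at least $\lambda s_k/2$. ∎

We also need some consequences of Cramer's rule. Let $M$ be a positive definite tridiagonal matrix of size $n$ with off-diagonal entries $-1$. Denote its leading principal minors by $D_0=1,D_1,\dots,D_n$. Then all entries of $M^{-1}$ are positive, and

$$M^{-1}(1,n)=\frac1{D_n},\qquad M^{-1}(1,1)=\sum_{k=1}^n\frac1{D_kD_{k-1}} .\tag{3.1}$$

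The second identity is the usual telescoping formula for a continued fraction.

*Proof of proposition 9.* If $r\ge1/\Gamma$, then $\lambda r\ge4$ and $H_{x,I}-E\ge\lambda r-2\ge\lambda r/2$. By induction on dyadic scales, it is enough to prove $(P_r)$ for $r<1/\Gamma$, assuming $(P_s)$ for all $s\ge2r$.

Let $\varphi(T^jx)\ge r$ on $I$. We may assume that $I$ is an interval. Put

$$E'=E+\frac{\lambda r}2,\qquad W=\{j\in I:\varphi(T^jx)<2r\}.$$

We must show that $H_{x,I}-E'\ge0$. If $W$ is empty, this follows from $(P_{2r})$, so we assume $W\neq\emptyset$.

*Step 1. A positive test configuration.* Let $J$ be a maximal interval of $I\setminus W$. By $(P_{2r})$, we have $H_{x,J}-E'\ge\lambda r/2$. For $j\in J$, let $g(j)$ be the number of neighbors of $j$ in $W$. Then $g\ge0$, $g\ne0$ and $\|g\|_2\le2$.

Define $\psi=(H_{x,J}-E')^{-1}g$ on each such $J$. Set $\psi=1$ on $W$ and $\psi=0$ outside $I$. Then

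$$0<\psi\le\max\Big\{1,\frac4{\lambda r}\Big\}\le\frac1r\ \text{ on }I,\qquad (H_{x,I}-E')\psi=0\ \text{ on }I\setminus W.\tag{3.2}$$

It suffices to prove that $(H_{x,I}-E')\psi\ge0$ on $W$. Indeed, the lowest eigenvalue of $H_{x,I}-E'$ has a nonnegative eigenvector, and pairing it with $\psi$ then shows that this eigenvalue is nonnegative.

Fix a site of $W$. After a shift, we may assume that it is $0$, so that $r\le d(x,z)<2r$.

*Step 2. The optimal configuration at $z$.* Let $N\ge1$ be the integer with $\Gamma^Nr\le1<\Gamma^{N+1}r$. Let $1\le|j|\le N$. Since $d\le1$, (H2) gives

$$\varphi(T^jz)\ge\delta^N\ge12\Lambda^Nr .$$

By (H1), $|\varphi(T^jx)-\varphi(T^jz)|\le2r\Lambda^{|j|}$. Hence $\varphi(T^jz)$ and $\varphi(T^jx)$ are both at least $2r$. In particular $W\cap[-N,N]=\{0\}$.

Put $D_n=\det(H_{z,[1,n]}-E)$ and $b=\lambda\delta/2\ge\Gamma^4$. The matrix $H_{z,[1,N]}-E$ is positive definite by $(P_{2r})$, and lemma 10 gives

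$$D_n\ge b^n\qquad(0\le n\le N).\tag{3.3}$$

Set $m_+=\sum_{n=1}^N(D_nD_{n-1})^{-1}$, and define $m_-$ in the same way from the intervals $[-n,-1]$.

Minimize $\langle(H_z-E)\xi,\xi\rangle$ over all $\xi$ supported in $[-N,N]$ with $\xi(0)=1$. By (3.1), the minimizer satisfies $\xi(\pm1)=m_\pm$, and the minimum is $-E-m_+-m_-$. As $H_z-E\ge0$, we obtain

$$-E\ge m_++m_- .\tag{3.4}$$

*Step 3. Copying this configuration to $x$.* We show that $\psi(\pm1)\le m_\pm+3r$. By symmetry we treat only the sign $+$.

For $n\le N$, put $D'_n=\det(H_{x,[1,n]}-E')$. The matrices defining $D_n$ and $D'_n$ have diagonal entries in $[0,\lambda+2]$, and corresponding entries differ by at most $3\lambda r\Lambda^n$. Change these entries one at a time. Each cofactor that occurs is bounded by $(\lambda+4)^{n-1}\le(2\lambda)^{n-1}$. Using (3.3) and $3n\le3^n$, we get

$$\Big|\frac{D_n'}{D_n}-1\Big|\le\frac{3n}2\,r\Big(\frac{4\Lambda}\delta\Big)^n\le\frac{r\Gamma^n}2\le\frac12 .$$

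Thus $D'_n\ge b^n/2$ and $D_n/D'_n\le1+r\Gamma^n$. For $1\le n\le N$, it follows that

$$\frac1{D'_nD'_{n-1}}\le\frac{1+3r\Gamma^n}{D_nD_{n-1}}\le\frac1{D_nD_{n-1}}+3r\,\Gamma^{-3n}.\tag{3.5}$$

Let $N'=\min\{N,\max I\}$. If $N'=0$, then $\psi(1)=0$ and there is nothing to prove. Otherwise $\psi$ solves the equation of (3.2) on $[1,N']$, with $\psi(0)=1$. So (3.1) gives

$$\psi(1)=\sum_{n=1}^{N'}\frac1{D'_nD'_{n-1}}+\frac{\psi(N'+1)}{D'_{N'}} .$$

By (3.5), the sum is at most $m_++r$. The last term vanishes if $N'<N$. If $N'=N$, it is at most $2/(rb^N)\le2r$, because $b^N\ge\Gamma^{2N+2}\ge r^{-2}$. This proves the claim.

*Step 4. Conclusion.* Step 3 and (3.4) give

$$\big((H_{x,I}-E')\psi\big)(0)=\lambda\varphi(x)-E-\frac{\lambda r}2-\psi(1)-\psi(-1)\ge\frac{\lambda r}2-6r\ge0 .$$

This is the inequality required in step 1. ∎

*Proof of theorem 3.* For $\eta>0$, unique ergodicity and (H2) give

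$$\int\log\max\{\varphi,\eta\}\,d\mu=\lim_{n\to\infty}\frac1n\sum_{j=1}^n\log\max\{\varphi(T^jz),\eta\}\ge\log\delta .$$

Letting $\eta\to0$, we get $\int\log\varphi\,d\mu\ge\log\delta$. In particular, almost every orbit avoids $z$.

Let $A=S_{f-E}$. The upper left entry of $A_n(x)$ is $\det(H_{x,[0,n-1]}-E)$. By proposition 9 and lemma 10,

$$\frac1n\int\log\|A_n\|\,d\mu\ge\log\frac\lambda2+\int\log\varphi\,d\mu\ge\log\frac{\lambda\delta}2>0 .$$

If $A$ were uniform, it would be uniformly hyperbolic by (F1). Then (F2) would give $E\notin\operatorname{spec}H_z$, contrary to the definition of $E$. ∎

## 4. Uniquely ergodic homeomorphisms

We now show that hypotheses 2 can always be met, with universal constants.

**Lemma 11.** *For every non-periodic point $z$, there is a metric satisfying hypotheses 2 with $\Lambda=2$ and $\delta=1/2$.*

*Proof.* Starting from any compatible metric $d_0$, put

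$$d_1(x,y)=\sup_{n\in\mathbb Z}2^{-|n|}d_0(T^nx,T^ny).$$

This is a compatible metric for which $T$ and $T^{-1}$ are $2$-Lipschitz. Define

$$\beta(r)=\sup_{n\ge1}\frac1n\,\#\{j:\ 1\le|j|\le n,\ d_1(T^jz,z)<r\}.$$

We claim that $\beta(r)\to0$ as $r\to0$. Let $\eta>0$. As $z$ is not periodic, $\mu(\{z\})=0$. So there is a continuous $g\ge0$, equal to $1$ near $z$, with $\int g\,d\mu<\eta/2$. By unique ergodicity, there is $n_0$ such that $\sum_{1\le|j|\le n}g(T^jz)\le\eta n$ for $n\ge n_0$. For small $r$, the $d_1$-ball of radius $r$ about $z$ lies in $\{g=1\}$ and contains no $T^jz$ with $1\le|j|<n_0$. For such $r$ we have $\beta(r)\le\eta$, as claimed.

Choose $r_k$ decreasing to $0$ with $\beta(r_k)\le2^{-k}$, and set

$$d(x,y)=\sum_{k\ge1}2^{-k}\min\{1,\ d_1(x,y)/r_k\}.$$

This is a compatible metric, bounded by $1$, and (H1) holds with $\Lambda=2$.

For $x\ne z$, let $k(x)$ be the number of indices $k$ with $d_1(x,z)<r_k$. Then $d(x,z)\ge2^{-k(x)}$. Moreover,

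$$\sum_{1\le|j|\le n}k(T^jz)\le n\sum_{k\ge1}\beta(r_k)\le n .$$

This gives (H2) with $\delta=1/2$. ∎

*Proof of theorem 1.* A uniquely ergodic homeomorphism has at most one periodic orbit. As $X$ is infinite, it contains a non-periodic point. Apply lemma 11 and theorem 3. ∎

## 5. Linearly repetitive subshifts

By (F3), the obstruction to an exponential dichotomy is a bounded orbit above some point $z$. We first show that this obstruction cannot be copied too accurately onto typical orbits. We then use linear repetitivity to count the copies.

**Definition 12.** A cocycle $A$ has the *copying property* if, for every $z\in X$ and $a>0$, there is a set of positive measure of points $y$ such that

$$\max_{0\le i<2j}\|A(T^iy)-A(T^{i-j}z)\|\le e^{-aj}\tag{5.1}$$

for infinitely many $j\ge1$.

**Proposition 13.** *If $T$ is minimal and $A$ has the copying property, then $A$ is uniform and its Oseledets splitting extends continuously to $X$.*

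*Proof.* Let $\chi_1>\dots>\chi_k$ be the distinct Lyapunov exponents of $A$, so that $\chi_1=L(A)$. Fix a real number $t$ different from all of them, and put $B=e^{-t}A$.

*Step 1.* We show that $B$ has an exponential dichotomy. Otherwise, (F3) gives $z\in X$ and a unit vector $v$ such that $C_0=\sup_{n\in\mathbb Z}\|B_n(z)v\|$ is finite.

Let $M\ge1$ bound $\|B\|$ and $\|B^{-1}\|$, and take $a>\log M$. Choose an Oseledets regular point $y$ satisfying (5.1) for infinitely many $j$. For these $j$, comparing the products one factor at a time gives

$$\|B_{\pm j}(T^jy)-B_{\pm j}(z)\|\le jM^{j+1}e^{-t}e^{-aj},$$

which tends to $0$. For large such $j$, the vector $w=B_{-j}(T^jy)v$ therefore satisfies

$$\|w\|\le C_0+1,\qquad\|B_j(y)w\|=1,\qquad\|B_{2j}(y)w\|\le C_0+1 .\tag{5.2}$$

Write $w=\sum w_i$ along the Oseledets spaces at $y$. By regularity,

$$\|B_n(y)w_i\|=e^{n(\chi_i-t)+o(n)}\|w_i\|$$

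uniformly in $w_i$, and the Oseledets projections at $T^ny$ have norm $e^{o(n)}$.

If $\chi_i<t$, the first bound in (5.2) shows that $w_i$ stays bounded, so $\|B_j(y)w_i\|\to0$. If $\chi_i>t$, the last bound gives $\|w_i\|\le e^{-2j(\chi_i-t)+o(j)}$, and again $\|B_j(y)w_i\|\to0$. This contradicts $\|B_j(y)w\|=1$.

*Step 2.* Let $s^t\oplus u^t$ be the splitting given by step 1. Its dimensions are constant, by minimality. At a regular point, $u^t$ is the sum of the Oseledets spaces with $\chi_i>t$, and $s^t$ is the sum of the others.

For $t>\chi_1$ we have $u^t=0$, so $\|A_n(x)\|\le C_te^{tn}$ for all $x$. For $t<\chi_1$ we have $u^t\ne0$, so $\|A_n(x)\|\ge C_t^{-1}e^{tn}$ for all $x$. Letting $t$ tend to $\chi_1$ from both sides shows that $A$ is uniform.

Finally, take $t'<\chi_i<t$ close to $\chi_i$. Since $u^t\subset u^{t'}$, the bundles $u^{t'}$ and $s^t$ span $\mathbb R^p$ everywhere. Their intersection is thus a continuous bundle, and it extends the $i$-th Oseledets space. ∎

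For the rest of the section, $X$ is infinite and linearly repetitive, and $K$ is given by (F4). The next lemma is the contraction argument of [15] with a variable proportion. Its statement is a symbolic form of Kurzweil's shrinking target theorem [18], which Chaika [6] extended to interval exchanges.

**Lemma 14.** *Let $(n_j)$ be a non-decreasing sequence of positive integers with $\sum1/n_j=\infty$, and let $z\in X$. Almost every point belongs to infinitely many of the cylinders $C_j=[T^{-j}z]_{n_j}$.*

*Proof.* Fix $j_0\ge1$ and put $U_N=X\setminus\bigcup_{j_0\le j\le N}C_j$. It suffices to show that $\mu(U_N)\to0$. Suppose instead that $\mu(U_N)\ge\eta>0$ for all $N$. Choose an integer $M\ge2K/\eta$ and put $q=KM+1$.

For $N\ge j_0$, partition $X$ into cylinders $D=[x]_{MN}$. Two centered cylinders are either disjoint or nested. So if $D$ meets both $U_N$ and its complement, it contains some $C_j$ with $j\le N$. There are at most $N$ such cylinders $D$, and their total measure is at most $K/M\le\eta/2$. Hence the cylinders $D$ contained in $U_N$ carry at least half of the measure of $U_N$.

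By (F4), each of them contains a point $T^{-j}z$ with $N<j\le qN$. For this $j$,

$$\mu(D\cap C_j)\ge\frac1{K\max\{MN,n_{qN}\}}\ge\frac1{K^2}\min\Big\{1,\frac N{n_{qN}}\Big\}\,\mu(D).$$

Summing over these cylinders, we obtain

$$\mu(U_{qN})\le\Big(1-\frac1{2K^2}\min\Big\{1,\frac N{n_{qN}}\Big\}\Big)\mu(U_N).$$

Apply this to $N=q^k$ for all large $k$. The series $\sum_kq^k/n_{q^{k+1}}$ diverges by Cauchy's condensation test. Therefore $\mu(U_N)\to0$, a contradiction. ∎

*Proof of theorem 5.* Put $\rho(n)=\log(1/\varepsilon_n)$. This sequence is nonnegative and non-decreasing.

*Item 1.* By proposition 13, it suffices to check the copying property. Fix $z$ and $a$. Since the series diverges, $\rho$ is unbounded, and we may define

$$m_j=\min\{m\ge1:\rho(m)\ge(a+1)j\},\qquad n_j=m_j+2j .$$

Then

$$\sum_{j\ge1}\frac1{m_j}=\sum_{j\ge1}\sum_{m\ge m_j}\frac1{m(m+1)}=\sum_{m\ge1}\frac{\lfloor\rho(m)/(a+1)\rfloor}{m(m+1)}=\infty .$$

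We have $2^k/n_{2^k}\ge\frac13\min\{1,2^k/m_{2^k}\}$. The condensation test, applied to both sequences, gives $\sum1/n_j=\infty$.

By lemma 14, almost every $y$ lies in $[T^{-j}z]_{n_j}$ for infinitely many $j$. For such $j$ and for $0\le i<2j$, we have $T^iy\in[T^{i-j}z]_{m_j}$. The left side of (5.1) is then $O(\varepsilon_{m_j})=O(e^{-(a+1)j})$. So (5.1) holds when $j$ is large.

*Item 2.* Convergence of the series implies $\sum_k2^{-k}\rho(2^k)<\infty$. Define

$$\sigma(0)=0,\qquad\sigma(2^k)=\rho(2^{k+1})+k+1\quad(k\ge0),$$

and interpolate linearly. The function $\sigma$ is increasing and unbounded, and $\sigma\ge\rho$. Put

$$Q=\sigma(1)+\sum_{k\ge0}2^{-k}\sigma(2^{k+1})<\infty .$$

Grouping the integers into dyadic blocks, we get

$$\sigma(n)-\sigma(n-1)\le Q,\qquad\sum_{n\ge1}\frac{\sigma(n)-\sigma(n-1)}n\le Q .\tag{5.3}$$

For $x\ne y$, let $\nu(x,y)=\min\{|i|:x_i\ne y_i\}$ and $d(x,y)=e^{-\sigma(\nu(x,y))}$. This defines a compatible ultrametric bounded by $1$. A shift changes $\nu$ by at most $1$, so (H1) holds with $\Lambda=e^Q$.

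Take any $z\in X$. Since $z\in[z]_n$, (F4) shows that $T^jz\in[z]_n$ for at most $KN/n$ indices $j\in[1,N]$. By (5.3),

$$-\sum_{j=1}^N\log d(T^jz,z)=\sum_{n\ge1}\big(\sigma(n)-\sigma(n-1)\big)\,\#\{1\le j\le N:T^jz\in[z]_n\}\le KQN .$$

The same bound holds for negative iterates. Thus (H2) holds with $\delta=e^{-KQ}$.

By theorem 3, the function $f=\lambda d(\cdot,z)-E$ defines a non-uniform cocycle $S_f$. Its variations satisfy $\operatorname{var}_n(f)\le\lambda e^{-\sigma(n)}\le\lambda\varepsilon_n$. ∎

*Proof of corollary 6.* If the series diverges, every $S_{f-E}$ is uniform. By (F1), it has positive exponent exactly when it is uniformly hyperbolic. By (F2), this happens exactly when $E$ is outside the spectrum.

If the series converges, the proof of item 2 gives a function for which the exponent is positive at the bottom of the spectrum. ∎

## 6. Boshernitzan subshifts

For Hölder cocycles, a fixed proportion of copies along a sparse sequence of scales is enough.

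*Proof of theorem 7.* Suppose that $\operatorname{var}_n(A)=O(e^{-\kappa n})$ with $\kappa>0$. We check the copying property. Fix $z$ and $a$, and choose an integer $q$ with $\kappa(q-2)>2a$.

Let $N$ be a large integer such that all words of length $N$ have measure at least $c/N$. We may assume $c\le1$. Put

$$n=\Big\lfloor\frac N{2q+1}\Big\rfloor,\qquad C=[z]_{qn},\qquad V_N=\bigcup_{n\le j<2n}T^{-j}C .$$

If $T^jy\in C$ with $n\le j<2n$, then $T^iy\in[T^{i-j}z]_{(q-2)n}$ for $0\le i<2j$. So, for large $N$, every point of $V_N$ satisfies (5.1) for some $j\ge n$.

Let $F_k$ be the set of points whose first visit to $C$ at a nonnegative time occurs at time $k$. We have $F_{k+1}\subset T^{-1}F_k$ and $\mu(V_N)=\sum_{k<n}\mu(F_k)$.

If $F_{n-1}$ is empty, so are all later $F_k$, and minimality gives $\mu(V_N)=1$. Otherwise, $F_{n-1}$ is a nonempty set determined by at most $N$ consecutive coordinates. In that case

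$$\mu(V_N)\ge n\,\mu(F_{n-1})\ge\frac{cn}N\ge\frac c{4q+2}.$$

The points lying in infinitely many $V_N$ therefore form a set of positive measure. Proposition 13 applies. ∎

## Appendix. Density of non-uniform cocycles

We prove theorem 8. The invariant directions are brought together by successive small rotations, in the spirit of the almost periodic examples of Millionshchikov [22] and Vinograd [25]. The first rotation comes from an argument of Mañé–Bochi type [5].

Since $\mu$ has no atom, $T$ has no periodic point. Let $\mathcal H$ be the set of uniformly hyperbolic $SL(2,\mathbb R)$ cocycles. It is open, and the directions $u_B(x)$, $s_B(x)$ depend continuously on $(B,x)\in\mathcal H\times X$ (see [11]). Let $R_t$ be the rotation of angle $t$. We consider the equation between directions

$$(R_tB)_m(z)\,u_B(z)=s_B(T^mz).\tag{A.1}$$

**Lemma 15.** *Let $A\notin\mathcal H$ be an $SL(2,\mathbb R)$ cocycle, $B\in\mathcal H$ and $0<\varepsilon<1$. Suppose that $\angle(A(x)\xi,B(x)\xi)\le\varepsilon/2$ for every point $x$ and direction $\xi$. Then (A.1) holds for some $z$, $m\ge1$ and $|t|\le\varepsilon$.*

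*Proof.* Suppose not. Parametrize the directions at $x$ by their angle from $s_B(x)$. Then $B(x)$ acts as an increasing homeomorphism $b_x$ of $[0,\pi]$.

For $|t|\le\varepsilon$, let $\xi_m^t(x)\in(0,\pi)$ be the coordinate of $(R_tB)_m(T^{-m}x)\,u_B(T^{-m}x)$. By continuity in $t$,

$$\xi^t_{m+1}(Tx)=b_x(\xi^t_m(x))+t .$$

Put $\alpha^+=\sup_{m\ge0}\xi_m^\varepsilon$ and $\alpha^-=\inf_{m\ge0}\xi_m^{-\varepsilon}$. Then $\alpha^+-\alpha^-\ge2\varepsilon$, and $b_x$ maps $[\alpha^-(x),\alpha^+(x)]$ into $[\alpha^-(Tx)+\varepsilon,\ \alpha^+(Tx)-\varepsilon]$.

The arcs $J(x)=[\alpha^-(x)+\varepsilon/4,\ \alpha^+(x)-\varepsilon/4]$ have lengths between $\varepsilon$ and $\pi-\varepsilon/2$. The matrix $A(x)$ maps $J(x)$ into $J(Tx)$, at distance at least $\varepsilon/4$ from the endpoints. It therefore contracts the Hilbert metrics of these arcs by a uniform factor. Hence the length of $A_n(x)J(x)$ decays exponentially, uniformly in $x$.

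This length is at least $\varepsilon\|A_n(x)\|^{-2}$. By (F1) we get $A\in\mathcal H$, a contradiction. ∎

Fix $z$ and $m\ge1$. The left side of (A.1) turns with angular speed at least $1$ as $t$ increases, and the equation fails at $t=0$. So for each $B\in\mathcal H$ it has a least positive solution, which we denote by $t(B)$.

**Lemma 16.** *For $B\in\mathcal H$ and $\eta>0$, there is a continuous $\theta:X\to[0,t(B)]$ such that $B'=R_\theta B$ satisfies*

$$B'\in\mathcal H,\qquad L(B')\ge L(B)-\eta,\qquad t(B')\le t(B)/2 .$$

*Proof.* Put $\tau=2t(B)/3$. By compactness, there are a neighborhood $U$ of $z$ and $0<\alpha<\min\angle(u_B,s_B)$ with the following property. For $x\in U$ and $t\in[0,\tau]$, the matrix $(R_tB)_m(x)$ sends every direction within $\alpha$ of $u_B(x)$ to a direction at angle at least $\alpha$ from $s_B(T^mx)$.

By hyperbolicity, there are $c,\kappa>0$ such that every unit vector $\xi$ at angle at least $\alpha$ from $s_B(x)$ satisfies

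$$\|B_n(x)\xi\|\ge c\|B_n(x)\|,\qquad\angle\big(B_n(x)\xi,u_B(T^nx)\big)\le c^{-1}e^{-\kappa n}.\tag{A.2}$$

For large $N$, choose a neighborhood $V\subset U$ of $z$ such that $V,TV,\dots,T^{m+N}V$ are disjoint. Take a continuous $h:X\to[0,1]$ supported in $V$ with $h(z)=1$, and set $\theta=\tau\sum_{0\le j<m}h\circ T^{-j}$.

Follow under $B'$ a unit vector $\xi\in u_B(x)$, with $x$ outside the tower $\bigcup_{0\le j<m}T^jV$. Whenever the vector enters $V$ within $\alpha$ of $u_B$, it leaves the tower at angle at least $\alpha$ from $s_B$. It then makes at least $N$ unperturbed steps. By (A.2) and induction, every entry occurs within $c^{-1}e^{-\kappa N}\le\alpha$ of $u_B$.

By the first inequality of (A.2), each passage through the tower costs a bounded factor. Hence

$$\|B'_n(x)\xi\|\ge c_1^{\,1+n/N}\|B_n(x)\|,$$

with $c_1>0$ independent of $N$. After decreasing $c_1$, the same lower bound holds for $\|B'_n(x)\|$ at every $x$, since orbits leave the tower within $m$ steps. For large $N$, this gives $B'\in\mathcal H$ by (F1), and $L(B')\ge L(B)-\eta$.

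Now take $x=T^{-n}z$ outside the tower and let $n\to\infty$. The vectors $B'_n(x)\xi$ grow exponentially, so their directions tend to $u_{B'}(z)$. Therefore $u_{B'}(z)\to u_B(z)$ as $N\to\infty$. The same argument in reversed time gives $s_{B'}(T^mz)\to s_B(T^mz)$. Since $(R_tB')_m(z)=(R_{t+\tau}B)_m(z)$, we conclude that $t(B')\to t(B)/3$. ∎

*Proof of theorem 8.* Let $A\notin\mathcal H$. Avila [2, theorem 1] proved that cocycles with positive exponent are dense in $C(X,SL(2,\mathbb R))$ whenever $T$ is not periodic on the support of $\mu$. If $A\notin\overline{\mathcal H}$, this result and (F1) give the conclusion.

Suppose then that $A\in\overline{\mathcal H}$, and let $0<\varepsilon<1$. Choose $B\in\mathcal H$ with $\|A-B\|_\infty\le\varepsilon$ and satisfying the assumption of lemma 15. That lemma provides $z$ and $m$ with $t(B)\le\varepsilon$, after reversing the orientation of the plane if necessary.

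By repeated use of lemma 16, we obtain $B^k\in\mathcal H$ with $t(B^k)\le2^{-k}\varepsilon$ and $L(B^k)\ge L(B)/2$. These cocycles converge uniformly to $B^\infty=R_\theta B$, where $0\le\theta\le2\varepsilon$. The function $L$ is upper semicontinuous, so $L(B^\infty)\ge L(B)/2>0$.

If $B^\infty$ belonged to $\mathcal H$, passing to the limit in (A.1) would give $u_{B^\infty}(T^mz)=s_{B^\infty}(T^mz)$, which is impossible. By (F1), $B^\infty$ is not uniform. It tends to $A$ as $\varepsilon\to0$. ∎
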